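\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\newtheorem{construction}[proposition]{Construction}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\STop}{\mathrm{STop}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\BC}{\mathrm{B}C}
\newcommand{\Odd}{\mathrm{Odd}}
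\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Diffeo}{Diffeo}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\Int}{Int}

\begin{document}
\title{Isotopy detects the exotic free involutions of the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the exotic free involutions of $S^4$ due to Cappell--Shaneson and to Fintushel--Stern are not smoothly isotopic to the antipodal map, although they are topologically isotopic and smoothly pseudo-isotopic to it. More generally, for every homotopy $4$-sphere we construct a homomorphism from its smooth mapping class group to $\Z/2$, whose value on a free involution is the Kirby--Siebenmann obstruction that distinguishes the quotient from $\RP^4$. So the isotopy class of a free involution determines the smooth $h$-cobordism class of its quotient. The proof uses no gauge theory. It also shows that $\pi_5(\Top(4)/\OO(4))\neq 0$.
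\end{abstract}
\maketitle

\section{Introduction}

Exotic behaviour in dimension four has two classical sources. Gauge theory supplies most of the known examples, beginning in the case of diffeomorphisms with those of Ruberman~\cite{Rub98}. The Kirby--Siebenmann invariant supplies far fewer, but they are older and more robust. The first were the fake projective spaces of Cappell--Shaneson~\cite{CS}, which are homeomorphic to $\RP^4$ but not smoothly $h$-cobordant to it. Fintushel--Stern~\cite{FS} found a manifold of this kind whose universal cover is the standard sphere, and Gompf~\cite{Gompf} later showed that one of the Cappell--Shaneson manifolds is also covered by the standard sphere. Thus $S^4$ has smooth free involutions that are not smoothly conjugate to the antipodal map $a$.

Orson, Powell, and Randal-Williams~\cite{OPRW} applied the Kirby--Siebenmann invariant to diffeomorphisms. They showed that it is the only obstruction to smoothing a topological pseudo-isotopy of a $4$-manifold $X$, and used it to find diffeomorphisms that are pseudo-isotopic topologically but not smoothly. Their obstruction lies in $H_2(X;\Z/2)$, so it vanishes for $S^4$. Indeed any two diffeomorphisms of $S^4$ of the same degree are smoothly pseudo-isotopic, because $\Theta_5=0$, and are topologically isotopic, by Quinn's annulus theorem~\cite{FQ}.

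In this article we show that the Kirby--Siebenmann invariant nevertheless obstructs smooth isotopy on $S^4$, if it is applied to a quotient. A free involution of $S^4$ has degree $-1$, so the following is the natural test case.

\begin{question}\label{q:main}
Is every smooth free involution of $S^4$ smoothly isotopic to the antipodal map?
\end{question}

\subsection{Isotopy detects the fake projective spaces}
Our main result answers Question~\ref{q:main} in the negative, for every involution whose quotient is not $h$-cobordant to $\RP^4$.

\begin{thmx}\label{thm:A}
For each smooth homotopy $4$-sphere $\Sigma$ there is a homomorphism
\[
\theta_\Sigma\colon \pi_0\Diffeo(\Sigma)\lra \Z/2
\]
with the following property. A smooth free involution $\iota$ of $\Sigma$ has $\theta_\Sigma(\iota)=0$ if and only if $\Sigma/\iota$ is smoothly $h$-cobordant to $\RP^4$. Moreover, smoothly isotopic free involutions of $\Sigma$ have smoothly $h$-cobordant quotients.
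\end{thmx}

\begin{corx}\label{cor:B}
Let $\iota$ be the Fintushel--Stern involution of $S^4$, or the deck involution of a Cappell--Shaneson manifold covered by $S^4$.
\begin{enumerate}[label=(\roman*)]
\item The involution $\iota$ is not smoothly isotopic to $a$. Thus $\iota\circ a$ is a diffeomorphism of $S^4$ that is topologically but not smoothly isotopic to the identity.
\item If $\iota\circ a$ is isotoped to have support in a ball, and is then implanted in any homotopy $4$-sphere $\Sigma$, the result has $\theta_\Sigma=1$.
\end{enumerate}
\end{corx}

That $S^4$ has an exotic diffeomorphism at all was proved only recently, by Kang--Park--Taniguchi~\cite{KPT}, using Seiberg--Witten theory for families. Corollary~\ref{cor:B} shows that an example has been available since 1981, and that it can be detected by homotopy theory alone.

\subsection{A second obstruction to smoothing topological isotopies}
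The homomorphism $\theta_\Sigma$ is a tangential invariant. Recall that the stabilisation map $\Top(4)/\OO(4)\to\Top/\OO$ is $5$-connected~\cite[Theorem~8.7A]{FQ}, and that $\pi_5(\Top/\OO)=0$. The next result says that this connectivity is sharp.

\begin{thmx}\label{thm:C}
There is a surjective homomorphism $\theta\colon\pi_5(\Top(4)/\OO(4))\to\Z/2$. There is a stably trivial topological $\R^4$-bundle over $S^6$ that admits no vector bundle structure.
\end{thmx}

Given a topological isotopy between diffeomorphisms of a closed $4$-manifold $X$, one may try to deform its derivative to a linear one, relative to the two ends. There are two obstruction groups, namely
\[
H^2(X;\pi_3(\Top(4)/\OO(4)))\cong H_2(X;\Z/2)\qquad\text{and}\qquad H^4(X;\pi_5(\Top(4)/\OO(4))).
\]
The first is the home of the invariant of~\cite{OPRW}. Theorem~\ref{thm:C} says that the second is nonzero, and Corollary~\ref{cor:B} says that the second obstruction really occurs. The content of Theorem~\ref{thm:A} is that the two are linked: a class in $\pi_3$ on the quotient forces a class in $\pi_5$ on the mapping torus of the deck involution.

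\subsection{Towards the proof of Theorem~\ref{thm:A}}
The mapping torus of $a$ is the boundary of a tubular neighbourhood of $\RP^4$ in $\RP^6$. If an exotic involution were isotopic to $a$, then the exotic linear structure on $T\RP^4$ would become standard on this boundary. Ignoring a linear correction, we would obtain a fibrewise homeomorphism of a rank four bundle over the neighbourhood, equal to the identity on the boundary, and with nonzero Kirby--Siebenmann class. We show that this cannot exist.

A homeomorphism $h$ of a vector space $V$ gives an odd map $v\mapsto h(v)-h(-v)$, and an odd map gives a virtual finite set of lines in $V$. Two distinct lines span a plane. If $V$ has rank four then the complement of this plane has rank two, so its third Stiefel--Whitney class vanishes. Summing a quadratic expression in this class over all pairs of lines, we obtain a degree six characteristic class $\mu$ that depends only on stable data and that vanishes in rank four. On the other hand, the stable class of our homeomorphism is the element $9-4[\Z/2]$ of the Burnside ring of $\Z/2$, and a short calculation shows that $\mu$ is nonzero on it.

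\subsection{Discussion}
The diffeomorphism of Kang--Park--Taniguchi is the deck involution of a double cover of $S^4$ branched along a Cappell--Shaneson $2$-knot; see~\cite{FMT} for another example of this kind. These involutions preserve orientation and fix a $2$-sphere, so they are different from the ones studied here. Earlier, Gabai--Gay--Hartman~\cite{GGH} announced an exotic diffeomorphism of $S^4$ to be detected by pseudo-isotopy theory, with the proof deferred to a sequel. In higher degrees, Watanabe~\cite{Wat} used configuration space integrals to find rational homotopy in $\Diffeo(S^4)$, and Lin--Xie~\cite{LX} showed that these integrals depend only on the linear structure on the vertical tangent microbundle.

The ingredients of $\mu$ are classical. Passing from an injective map to an odd map is Haefliger's deleted product construction~\cite{Hae}. The description of odd maps by framed submanifolds of projective space is due to Becker--Schultz~\cite{BS}. The operation $\lambda$ that forms unordered pairs is the stable James--Hopf invariant, in the form studied by Segal~\cite{Segal} and Crabb~\cite{Crabb}. The idea of comparing fake projective spaces through equivariant maps of odd degree comes from the study of Brieskorn involutions~\cite{Giffen}.

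We do not settle the question that motivates~\cite{OPRW}, of whether topological isotopy implies stable smooth isotopy. Our diffeomorphism does not bear on it, since every orientation-preserving diffeomorphism of $S^4$ is stably isotopic to the identity~\cite{Quinn,GGHKP}. We also do not determine the kernel of $\theta$, nor do we evaluate $\theta_{S^4}$ on the diffeomorphisms of~\cite{KPT} and~\cite{GGH}.

\vspace{2ex}
\noindent\textbf{Organisation.}
In Section~\ref{sec:reform} we reduce all of the results above to one statement about $\Top(4)/\OO(4)$, Theorem~\ref{thm:technical}. Section~\ref{sec:norms} sets up the stable homotopy theory of odd maps. In Section~\ref{sec:mu} we construct $\mu$ and $\theta$, in Section~\ref{sec:compute} we evaluate $\mu$ on $\RP^6$, and in Section~\ref{sec:proof} we prove Theorem~\ref{thm:technical}.

\vspace{2ex}
\noindent\textbf{Conventions.}
Cohomology has $\Z/2$ coefficients unless others are shown. The group $\Top(n)$ consists of the homeomorphisms of $\R^n$ that fix the origin, and fibrewise homeomorphisms of vector bundles fix the zero section. Vector bundles have Euclidean metrics. We write $L$ for the tautological line bundle on $\RP^n$, and $w=w_1(L)$. The group $\Diffeo(\Sigma)$ includes orientation-reversing diffeomorphisms.

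\section{Reformulation via linear structures}\label{sec:reform}

\subsection{Linear structures}
Write $Y:=\Top(4)/\OO(4)$. The map $Y\to\Top/\OO$ is $5$-connected~\cite[Theorem~8.7A]{FQ}, and the only nonzero homotopy group of $\Top/\OO$ below degree seven is $\pi_3\cong\Z/2$~\cite[Essay~V]{KS}. Therefore
\begin{equation}\label{eq:groups}
\pi_iY=0 \text{ for } i=0,1,2,4,\qquad \pi_3Y\cong\Z/2,\qquad \pi_5\Top=\pi_6\Top=0.
\end{equation}
The groups $\Homeo(S^4)$ and $\OO(5)$ fibre over $S^4$ with fibres equivalent to $\Top(4)$ and $\OO(4)$. Hence the pair $(\Homeo(S^4),\OO(5))$ is $2$-connected.

For a rank four vector bundle $V\to B$, let $Y(V)=\Top(V)/\OO(V)$ be the associated bundle with fibre $Y$. It has a base section $s_0$. A section $s$ of $Y(V)$ is a vector bundle structure on the underlying topological $\R^4$-bundle, and we call it a \emph{linear structure}. The primary obstruction to a homotopy from $s$ to $s_0$ is the Kirby--Siebenmann class
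\[
c(s)\in H^3(B;\pi_3Y)=H^3(B).
\]
By Kister's theorem, a homeomorphism $\varphi\colon Q\to X$ of smooth $4$-manifolds gives a linear structure $s_\varphi$ on $TX$, well-defined up to homotopy, and the same holds in families. The class $c(s_\varphi)$ is the Casson--Sullivan invariant of $\varphi$; see~\cite{Galvin}.

Suppose that $B$ is the total space of a linear $S^4$-bundle over a graph. Then $B$ has a cell structure with cells only in dimensions $0$, $1$, $4$, and $5$. By~\eqref{eq:groups}, every linear structure $s$ over $B$ is homotopic to $s_0$ on the $4$-skeleton, and the remaining obstruction is a well-defined class
\[
o(s)\in H^5(B;\pi_5Y),
\]
with local coefficients.

\subsection{The reformulation}
Let $E:=(S^4\times S^1)/{\pm1}$. The projection $E\to\RP^1$ exhibits $E$ as the mapping torus of $a$. Write $p\colon E\to\RP^4$ for the other projection. The vertical tangent bundle of $E\to\RP^1$ is $p^*T\RP^4$.

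\begin{theorem}\label{thm:technical}
There is a homomorphism $\theta\colon\pi_5Y\to\Z/2$, invariant under the action of $\OO(4)$, such that every linear structure $s$ on $T\RP^4$ satisfies
\[
\langle\theta_*o(p^*s),[E]\rangle=\langle c(s),[\RP^3]\rangle.
\]
\end{theorem}

We will also use the following standard fact.

\begin{lemma}\label{lem:pi4}
The map $\pi_4\SO(4)\to\pi_4\Top(4)$ is injective. Hence $\pi_5Y$ is the cokernel of $\pi_5\SO(4)\to\pi_5\Top(4)$.
\end{lemma}

\begin{proof}
The action of $\Top(4)$ on $\R^4\setminus\{0\}$ gives a map to the space $\G(4)$ of self-equivalences of $S^3$. We have $\SO(4)\cong S^3\times\SO(3)$ and $\SG(4)\simeq S^3\times\Omega^3_1S^3$. On $\pi_4$, the map between them is the sum of the identity of $\pi_4S^3$ and $J\colon\pi_4\SO(3)\to\pi_7S^3$. The latter is an isomorphism. Indeed $J$ takes a generator of $\pi_3\SO(3)$ to a generator of $\pi_6S^3$, and composing with $\eta$ takes these to generators of $\pi_4\SO(3)\cong\Z/2$ and $\pi_7S^3\cong\Z/2$~\cite[Chapter~V]{Toda}.
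\end{proof}

In the rest of this section we assume Theorem~\ref{thm:technical} and deduce the results in the introduction.

\begin{construction}\label{con:theta}
Let $\Sigma$ be a smooth homotopy $4$-sphere and let $M'$ be a smooth $\Sigma$-bundle over a graph. The fibre is homeomorphic to $S^4$ by Freedman's theorem. As $(\Homeo(S^4),\OO(5))$ is $2$-connected, there is a topological bundle isomorphism from $M'$ to a linear $S^4$-bundle $M$. For the same reason, any two such isomorphisms agree up to fibrewise isotopy and composition with a linear isomorphism. The vertical tangent bundle of $M'$ gives a linear structure $s$ on that of $M$. So we obtain a class $\theta_*o(s)\in H^5(M)\cong H^5(M')$, which is independent of choices and natural under pullback.

For $f\in\Diffeo(\Sigma)$, define $\theta_\Sigma(f)\in\Z/2$ by evaluating this class on the mapping torus of $f$. This depends only on the isotopy class of $f$. To see that $\theta_\Sigma$ is a homomorphism, take the bundle $M'$ over $S^1\vee S^1$ with monodromies $f$ and $f'$. In $H_5(M';\Z/2)\cong H_1(S^1\vee S^1;\Z/2)$, the mapping torus of $f\circ f'$ represents the sum of the mapping tori of $f$ and $f'$.
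\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:A} assuming Theorem~\ref{thm:technical}]
Let $\iota$ be a smooth free involution of $\Sigma$. The quotient $Q:=\Sigma/\iota$ is a smooth manifold homotopy equivalent to $\RP^4$. Closed topological manifolds in this homotopy type are classified by the Kirby--Siebenmann invariant~\cite{Rub84,HKT}, so there is a homeomorphism $\varphi\colon Q\to\RP^4$.

The mapping torus of $\iota$ is $(\Sigma\times S^1)/(\iota\times-1)$. A lift of $\varphi$ to universal covers identifies it with $E$, as a topological bundle over $\RP^1$. The resulting linear structure on the vertical tangent bundle of $E$ is $p^*s_\varphi$. By Theorem~\ref{thm:technical},
\begin{equation}\label{eq:formula}
\theta_\Sigma(\iota)=\langle c(s_\varphi),[\RP^3]\rangle
\end{equation}
for every choice of $\varphi$.

The class $c(s_\varphi)$ is the only obstruction to smoothing the mapping cylinder of $\varphi$ relative to its boundary~\cite[Essay~IV]{KS}. So if $\theta_\Sigma(\iota)=0$ then $Q$ is smoothly $h$-cobordant to $\RP^4$. Conversely, a smooth $h$-cobordism from $Q$ to $\RP^4$ is topologically a product~\cite[Theorem~7.1A]{FQ}, as the group $\Z/2$ is good and has trivial Whitehead group. The product structure gives a $\varphi$ with $c(s_\varphi)=0$, and so $\theta_\Sigma(\iota)=0$.

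Finally, if $\iota_0$ and $\iota_1$ are isotopic, then~\eqref{eq:formula} gives $c(s_{\varphi_0})=c(s_{\varphi_1})$. The homeomorphism $\varphi_1^{-1}\circ\varphi_0$ between the quotients then has vanishing Casson--Sullivan invariant, so its mapping cylinder can be smoothed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The quotient $S^4/\iota$ is not smoothly $h$-cobordant to $\RP^4$ by~\cite{FS,CS}; see also~\cite{Stolz}. So $\theta_{S^4}(\iota)=1$, while $\theta_{S^4}(a)=0$. This proves (i).

For (ii), let $f$ be isotopic to $\iota\circ a$ and supported in a ball $D\subseteq S^4$, and identify $D$ with a ball in $\Sigma$. Extend this identification to a homeomorphism $\Sigma\to S^4$. Use the Alexander isotopy in $D$ to trivialise the mapping tori of $f$ on $S^4$ and on $\Sigma$. The two resulting linear structures over $S^4\times S^1$ agree on $D\times S^1$. On the complement, the first is $s_0$, and the second is pulled back from a linear structure on the $4$-ball $S^4\setminus\Int D$ that equals $s_0$ on the boundary. As $\pi_4Y=0$ they are homotopic, so $\theta_\Sigma(f)=\theta_{S^4}(f)=1$.
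\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C} assuming Theorem~\ref{thm:technical}]
As $\RP^4$ is $4$-dimensional, obstruction theory provides a linear structure $s$ on $T\RP^4$ with $c(s)\neq0$. So $\theta$ is surjective by Theorem~\ref{thm:technical}. By Lemma~\ref{lem:pi4} there is an element of $\pi_5\Top(4)$ that does not come from $\pi_5\SO(4)$. It is the clutching function of a bundle over $S^6$ with no vector bundle structure, and this bundle is stably trivial because $\pi_5\Top=0$.
\end{proof}

\section{Norms and odd maps}\label{sec:norms}

In this section $B$ is a finite complex, and $C$ is the group of order two, acting trivially on $B$. We refer to~\cite{LMS,Crabb} for equivariant stable homotopy theory.

\subsection{Unordered pairs}
For a space $X$, write
\[
\omega(B;X):=[\Sigma^\infty B_+,\Sigma^\infty X_+].
\]
The group $\omega(B):=\omega(B;\pt)$ is the stable cohomotopy ring of $B$. A finite covering $Z\to B$ with a map $Z\to X$ determines an element of $\omega(B;X)$ by transfer, and we think of a general element as a family of virtual finite sets with labels in $X$. In particular a map $e\colon B\to X$ determines an element, again denoted $e$, which we call \emph{one-sheeted}. There are products $\omega(B;X)\times\omega(B;X')\to\omega(B;X\times X')$, and each $y\in\omega(B;X)$ induces $y^*\colon H^*(X)\to H^*(B)$, additively in $y$. We write $\omega_C$ for the corresponding groups of $C$-equivariant stable maps.

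Let $C$ act on $X\times X$ by exchanging the factors. Write $D_2X$ for the homotopy orbit space, and $q\colon X\times X\to D_2X$ for the natural map. The tom Dieck splitting is an isomorphism
\[
\Delta_*+\tr\colon\omega(B;X)\oplus\omega(B;D_2X)\overset{\cong}\lra\omega_C(B;X\times X),
\]
where $\Delta$ is the diagonal, and where the first component is recovered by taking geometric fixed points. An element $y\in\omega(B;X)$ has a \emph{norm} $N(y)=y\wedge y\in\omega_C(B;X\times X)$, whose geometric fixed points are $y$. Hence there is a unique $\lambda(y)\in\omega(B;D_2X)$ with
\begin{equation}\label{eq:lambda}
N(y)=\Delta_*y+\tr\lambda(y).
\end{equation}
The operation $\lambda$ is natural in $B$ and $X$. If $y$ is given by a covering $Z\to B$, then $N(y)$ is given by $Z\times_BZ$, so $\lambda(y)$ is given by the covering of unordered pairs of distinct points of $Z$. In particular $\lambda$ vanishes on one-sheeted elements. Expanding $N(y+y')$ gives
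\begin{equation}\label{eq:sum}
\lambda(y+y')=\lambda(y)+\lambda(y')+q_*(y\cdot y'),
\end{equation}
and so $\lambda(ny)=n\lambda(y)+\binom n2q_*(y\cdot y)$ for $n\geq0$.

Let $\rho\in H^3(X)$. Steenrod's external square $P(\rho)\in H^6(D_2X)$ is natural in $X$, satisfies $q^*P(\rho)=\rho\times\rho$, and is zero if $\rho=0$. Define
\[
m_\rho\colon\omega(B;X)\lra H^6(B);\qquad y\longmapsto\lambda(y)^*P(\rho).
\]

\begin{lemma}\label{lem:m}
The function $m_\rho$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{it:quad} $m_\rho(y+y')=m_\rho(y)+m_\rho(y')+y^*\rho\smile(y')^*\rho$.
\item\label{it:two} $m_\rho(y+2y')=m_\rho(y)+((y')^*\rho)^2$, and $m_\rho(y+4y')=m_\rho(y)$.
\item\label{it:vanish} If $y$ lifts along a map $X'\to X$ that pulls $\rho$ back to zero, then $m_\rho(y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~\ref{it:quad} follows from~\eqref{eq:sum}. It gives $m_\rho(2y')=((y')^*\rho)^2$, and since $(2y')^*\rho=0$ we obtain~\ref{it:two}. Part~\ref{it:vanish} is naturality.
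\end{proof}

\subsection{Odd maps}
Let $\Odd(n)$ be the space of continuous maps $g\colon\R^n\to\R^n$ with $g(-v)=-g(v)$ and $g^{-1}(0)=\{0\}$. The group $\OO(n)$ acts on it by conjugation, so we may speak of a fibrewise odd map $g$ of a vector bundle $V\to B$. Letting $C$ act on $V$ by $-1$, such a $g$ has an equivariant degree $\deg_Cg\in\omega_C(B)$ at the zero section. On fixed points $g$ is the identity of the zero section. Since $D_2(\pt)=\BC$, there is therefore a unique $z(g)\in\omega(B;\BC)$ with
\[
\deg_Cg=1-\tr z(g).
\]
It is unchanged on replacing $g$ by $g\times\Id$ on $V\oplus V'$, and $z(\Id)=0$. We regard $\BC$ as the classifying space for line bundles.

A homeomorphism $h\in\Top(n)$ gives an element $b(h)\in\Odd(n)$, defined by
\[
b(h)(v):=\tfrac12\big(h(v)-h(-v)\big).
\]
The map $b$ is $\OO(n)$-equivariant, commutes with stabilisation, and is the inclusion on $\OO(n)$.

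\begin{lemma}\label{lem:norm}
Let $h$ be a fibrewise homeomorphism of a vector bundle $V\to B$, and let $x\in\omega(B)$ be its degree, which is a unit. Then $z(b(h))=-x^{-1}\lambda(x)$.
\end{lemma}

\begin{proof}
The norm $N(x)$ is the equivariant degree of $h\times h$ on $V\oplus V$, with $C$ exchanging the summands. Write points of $V\oplus V$ as $(u+v,u-v)$, so that $C$ fixes $u$ and negates $v$. In these coordinates $h\times h=(\alpha,\beta)$, where
\[
\alpha(u,v)=\tfrac12\big(h(u+v)+h(u-v)\big),\qquad\beta(u,v)=\tfrac12\big(h(u+v)-h(u-v)\big).
\]
Consider the equivariant homotopy $(u,v)\mapsto(\alpha(u,tv),\beta(tu,v))$ for $t\in[0,1]$. As $h$ is injective, the second component vanishes only if $v=0$. The first component is then $h(u)$, which vanishes only if $u=0$. So the degree is constant along the homotopy. At $t=0$ the map is $h\times b(h)$. Thus $N(x)=x\cdot(1-\tr z(b(h)))$, and we compare with~\eqref{eq:lambda}.
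\end{proof}

The element $z(g)$ depends only on the stable class of $g$. The next proposition records what is gained by knowing the bundle $V$ on which $g$ is defined. Let $P\to B$ be the projective bundle of $V$, with tautological line bundle $\sigma$, and let
\[
F:=\big((P\times_BP)\setminus\Delta\big)/C
\]
be the bundle of unordered pairs of distinct lines. The line bundle $\sigma$ gives maps $P\to\BC$ and $F\to D_2\BC$. For a fibre bundle $M\to B$, write $\omega_B(M)$ for the group of fibrewise stable homotopy classes of maps from $B\times S^0$ to $M$ with a disjoint base section added. A map $M\to X$ induces $\omega_B(M)\to\omega(B;X)$.

\begin{proposition}\label{prop:lift}
If $g$ is a fibrewise odd map of $V$, then $\lambda(z(g))\in\omega(B;D_2\BC)$ is the image of an element of $\omega_B(F)$.
\end{proposition}

\begin{proof}
We use fibrewise Atiyah duality, in both its ordinary and its $C$-equivariant form; see~\cite[Part~II]{CJ} and~\cite[Chapter~18]{MS}. If $M\to B$ is a smooth bundle with closed fibres and vertical tangent bundle $\tau$, it identifies $\omega_B(M)$ with the group of stable sections over $M$ of the sphere bundle $S^\tau$. It takes products to smash products, and the inclusion of a closed subbundle $M'\subseteq M$ to the Gysin map. A stable section that is null over $M'$ corresponds to an element coming from $\omega_B(M\setminus M')$.

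We first describe $z(g)$, following~\cite{BS}. After a homotopy, we may assume that $g$ preserves the unit sphere bundle $S(V)$. The vertical tangent bundle of $P$ is $\tau=\Hom(\sigma,\sigma^\perp)$, and $\Hom(\sigma,V)=\R\oplus\tau$. Since $g$ is odd, it defines a section of the unit sphere bundle of $\Hom(\sigma,V)$. Stereographic projection from the inclusion $\sigma\subseteq V$ turns this into a section $s$ of $S^\tau$, whose zeros are the lines $[v]$ with $g(v)=-v$. Let $y\in\omega_B(P)$ be the dual of $s$.

We claim that $y$ maps to $z(g)$. The difference $1-\deg_Cg$ is the local degree along the zero set of the equivariant homotopy
\[
[0,1]\times S(V)\lra V;\qquad(t,v)\longmapsto(1-t)v+tg(v),
\]
on whose domain $C$ acts freely. The zeros are the points with $t=1/2$ and $g(v)=-v$. Near them, split $V$ as $\R v\oplus v^\perp$. The first component of the homotopy is strictly decreasing in $t$, and the second is a positive multiple of $s$. So $1-\deg_Cg$ is the transfer of the image of $y$, up to a universal sign. The case of $g=-\Id$ on $\R$, where $\deg_Cg=1-[C]$ and $y=1$, shows that the sign is positive. This proves the claim.

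Now work equivariantly on $P\times_BP$. The norm $N(y)$ is dual to $s\wedge s$, and $\Delta_*y$ is dual to the Gysin image $\Delta_!s$. Over the diagonal, $s\wedge s$ is the composite of $s$ with the diagonal map $S^\tau\to S^\tau\wedge S^\tau$. Over the diagonal, $\Delta_!s$ is the composite of $s$ with the map $S^\tau\to S^{\tau\oplus\tau}$ induced by the inclusion of the tangent bundle of the diagonal. These are the same map. Hence $N(y)-\Delta_*y$ comes from the equivariant fibrewise stable homotopy of $(P\times_BP)\setminus\Delta$. The action on this space is free, so by the Adams isomorphism $N(y)-\Delta_*y$ is the transfer of an element $y_2\in\omega_B(F)$. Pushing forward along $P\to\BC$ and comparing with~\eqref{eq:lambda}, we see that $y_2$ maps to $\lambda(z(g))$.
\end{proof}

\section{Construction of the invariant}\label{sec:mu}

\subsection{A characteristic class that vanishes in rank four}
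The space $D_2\BC$ classifies unordered pairs of lines. Let $\gamma$ be the rank two bundle over it given by the direct sum of the two lines. Let $\xi$ be the universal stable bundle over $\BO$, and set
\[
\rho:=w_3(\xi-\gamma)\in H^3(\BO\times D_2\BC).
\]

\begin{definition}\label{def:mu}
Given a vector bundle $V\to B$ and $z\in\omega(B;\BC)$, let $[V]\in\omega(B;\BO)$ be the one-sheeted element that classifies $V$, and define
\[
\mu(V,z):=m_\rho\big([V]\cdot\lambda(z)\big)\in H^6(B).
\]
\end{definition}

This is natural in $B$, depends only on the stable class of $V$, and vanishes if $z=0$.

\begin{proposition}\label{prop:vanish}
If $V$ has rank four and $g$ is a fibrewise odd map of $V$, then $\mu(V,z(g))=0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:lift}, $\lambda(z(g))$ is the image of some $y_2\in\omega_B(F)$. As $y_2$ is fibrewise, its image under $F\to B\times D_2\BC\to\BO\times D_2\BC$ is $[V]\cdot\lambda(z(g))$. Over $F$ the two lines are distinct, so $\gamma$ embeds in the pullback of $V$. Its orthogonal complement has rank two, and hence $\rho$ pulls back to zero on $F$. Now apply Lemma~\ref{lem:m}~\ref{it:vanish}.
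\end{proof}

\subsection{The homomorphism $\theta$}
Let $\Odd$ be the colimit of the spaces $\Odd(n)$, and form the homotopy orbit spaces
\[
\cG_4:=\Odd(4)_{h\OO(4)}\qquad\text{and}\qquad\cG:=\Odd_{h\OO}.
\]
They classify rank four bundles, respectively stable bundles, equipped with a fibrewise odd map. The rule $(V,g)\mapsto\mu(V,z(g))$ is natural on finite complexes and invariant under stabilisation, so it defines a class $\mu\in H^6(\cG)$.

The identity map gives sections $\BO(4)\to\cG_4$ and $\BO\to\cG$. Let $\cA$ be the homotopy pushout of $\cG_4\leftarrow\BO(4)\to\BO$, and regard the natural map $\cA\to\cG$ as an inclusion. The class $\mu$ vanishes on $\cG_4$ by Proposition~\ref{prop:vanish}, and on $\BO$ because $z(\Id)=0$. Since $H^5(\BO)\to H^5(\BO(4))$ is onto, the Mayer--Vietoris sequence shows that $\mu$ vanishes on $\cA$. We fix, once and for all, a lift
\[
\bar\mu\in H^6(\cG,\cA).
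\]

By~\eqref{eq:groups} the boundary map $\pi_6(\Top,\Top(4))\to\pi_5\Top(4)$ is an isomorphism. Define $\widetilde\theta$ to be the composition
\[
\pi_5\Top(4)\cong\pi_6(\Top,\Top(4))\overset{b_*}\lra\pi_6(\Odd,\Odd(4))\lra H_6(\cG,\cA;\Z/2)\overset{\bar\mu}\lra\Z/2,
\]
where the middle map is the Hurewicz map followed by the inclusion of the fibre. It is invariant under conjugation by $\OO(4)$, because conjugation does not change the homotopy class of the inclusion $(\Odd,\Odd(4))\to(\cG,\cG_4)$.

\begin{lemma}\label{lem:linear}
The homomorphism $\widetilde\theta$ vanishes on the image of $\pi_5\SO(4)$.
\end{lemma}

\begin{proof}
As $\pi_5\SO=0$, such an element is represented by a map $(D^6,S^5)\to(\SO,\SO(4))$. We show that every class in $H^6(\SO,\SO(4))$ pulls back to zero along it.

Recall that $H^*(\SO)=\Z/2[\beta_1,\beta_3,\beta_5,\dots]$, with $\beta_i$ primitive of degree $i$ and $\Sq^1\beta_5=\beta_3^2$, and that restriction is a surjection onto $H^*(\SO(4))=\Z/2[\beta_1,\beta_3]/(\beta_1^4,\beta_3^2)$. So $H^*(\SO,\SO(4))$ is the ideal generated by $\beta_1^4$, $\beta_3^2$, $\beta_5,\dots$. In degree six it is spanned by
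\[
\beta_1^2\cdot\beta_1^4,\qquad\beta_1\cdot\beta_5,\qquad\Sq^1\beta_5.
\]
Each is obtained from a relative class of degree four or five, and $H^*(D^6,S^5)$ vanishes in those degrees.
\end{proof}

\begin{definition}\label{def:theta}
Let $\theta\colon\pi_5Y\to\Z/2$ be the $\OO(4)$-invariant homomorphism induced by $\widetilde\theta$, using Lemmas~\ref{lem:pi4} and~\ref{lem:linear}.
\end{definition}

\section{A calculation on $\RP^6$}\label{sec:compute}

An orientation-preserving fibrewise homeomorphism $t$ of a vector bundle over $\RP^6$ determines a class in the group $[\RP^6,\STop]$, by taking the product with the identity of an inverse bundle. Its image in $[\RP^6,\Top/\OO]=H^3(\RP^6)$ is its Kirby--Siebenmann class $c(t)$. Its image in $[\RP^6,\SG]$ is its degree, when $[\RP^6,\SG]$ is identified with the multiplicative group of elements of $\omega(\RP^6)$ of augmentation one. The goal of this section is the following.

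\begin{proposition}\label{prop:compute}
Let $t$ be a fibrewise homeomorphism of $5L\oplus\R^k$ over $\RP^6$ that is the identity over $\RP^1$. Then
\[
\mu\big(5L,z(b(t))\big)=c(t)^2\in H^6(\RP^6).
\]
\end{proposition}

Let $d\in\omega(\RP^6)$ be the class of the double cover $S^6\to\RP^6$. It satisfies $d^2=2d$. The element $3-d$ has augmentation one, and we set
\[
x:=(3-d)^2=9-4d\in[\RP^6,\SG].
\]
We will compute $\mu$ on $x$, and then show that $x$ is the degree of $t$ whenever $c(t)\neq0$.

\begin{lemma}\label{lem:muofx}
We have $\mu(5L,-x^{-1}\lambda(x))=w^6$.
\end{lemma}

\begin{proof}
Let $e_0,e_1\in\omega(\RP^6;\BC)$ be the one-sheeted elements labelled by the trivial line bundle and by $L$. For $X=\pt$, the map $q_*$ in~\eqref{eq:sum} is multiplication by $e_0$. The double cover has a single unordered pair in each fibre, and the orderings of this pair form the double cover again, so $\lambda(d)=e_1$.

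Put $u:=2-d$, so that $u^2=2u$ and $x=1+4u$. From~\eqref{eq:sum} we find $\lambda(2)=e_0$ and $\lambda(-d)=2de_0-e_1$. Hence
\[
\lambda(u)=\lambda(2)+\lambda(-d)-2de_0=e_0-e_1,
\]
and
\[
\lambda(x)=4\lambda(u)+6u^2e_0+4ue_0=4(e_0-e_1)+16ue_0.
\]
Since $x^{-1}=1-4ux^{-1}$, it follows that
\[
z:=-x^{-1}\lambda(x)=4e_0+4e_1+8z'
\]
for some $z'\in\omega(\RP^6;\BC)$.

Apply $\lambda$ once more, and write $e_{ij}:=q_*(e_i\cdot e_j)$. By~\eqref{eq:sum}, the term $8z'$ contributes a multiple of four, since $\binom82=28$. Also $\lambda(4e_0+4e_1)=6e_{00}+6e_{11}+16e_{01}$. So
\[
\lambda(z)=2e_{00}+2e_{11}+4z''
\]
for some $z''$. The elements $e_{00}$ and $e_{11}$ are one-sheeted, and they pull $\gamma$ back to $\R^2$ and to $2L$ respectively. By Lemma~\ref{lem:m}~\ref{it:two},
\[
\mu(5L,z)=w_3(5L-\R^2)^2+w_3(5L-2L)^2=(10w^3)^2+(w^3)^2=w^6.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:toplift}
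The element $x$ lies in the image of $[\RP^6,\STop]\to[\RP^6,\SG]$.
\end{lemma}

\begin{proof}
Since $x$ is a square, it suffices to show that the group $[\RP^6,\G/\Top]$, under Whitney sum, has exponent two. There are classes $k_2,k_6\in H^*(\G/\Top;\Z/2)$ and $l_4\in H^4(\G/\Top;\Z_{(2)})$ that give a $2$-local equivalence
\[
\G/\Top\lra K(\Z/2,2)\times K(\Z_{(2)},4)\times K(\Z/2,6)
\]
through degree seven, and the Kervaire classes $k_2$ and $k_6$ are primitive for Whitney sum; see~\cite{BMM} and~\cite[Chapter~4]{MM}. The class $l_4$ is primitive too, because $H^4(\G/\Top\wedge\G/\Top;\Z_{(2)})=\Hom(\Z/2,\Z_{(2)})=0$. The reduced homology of $\RP^6$ is $2$-torsion, so these classes give an injective homomorphism
\[
[\RP^6,\G/\Top]\lra H^2(\RP^6)\oplus H^4(\RP^6;\Z_{(2)})\oplus H^6(\RP^6)\cong(\Z/2)^3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compute}]
Below degree seven the only nonzero homotopy groups of $\SO$ are $\pi_1\cong\Z/2$ and $\pi_3\cong\Z$. As $H^3(\RP^6;\Z)=0$, restriction $[\RP^6,\SO]\to[\RP^1,\SO]$ is injective. Moreover $\pi_1\SO\cong\pi_1\STop\cong\pi_1\SG$. From the exact sequence
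\[
[\RP^6,\SO]\lra[\RP^6,\STop]\overset{c}\lra H^3(\RP^6)\cong\Z/2
\]
we see that a class in $[\RP^6,\STop]$ which is trivial on $\RP^1$ is determined by $c$.

If $c(t)=0$, then $t$ is therefore stably trivial. So its degree is $1$, and $z(b(t))=0$ by Lemma~\ref{lem:norm}. Both sides of the formula vanish.

Suppose that $c(t)=w^3$. Let $t'\in[\RP^6,\STop]$ be a lift of $x$, which exists by Lemma~\ref{lem:toplift}. It is trivial on $\RP^1$, because $x$ is a square and $\pi_1\SG\cong\Z/2$. It is not trivial on $\RP^6$, because $x\neq1$ by Lemma~\ref{lem:muofx}. So $c(t')=w^3$, and hence $t=t'$ in $[\RP^6,\STop]$. Thus $t$ has degree $x$, and Lemmas~\ref{lem:norm} and~\ref{lem:muofx} give $\mu(5L,z(b(t)))=w^6$.
\end{proof}

\section{Proof of Theorem~\ref{thm:technical}}\label{sec:proof}

Write $\RP^6=U\cup_EN$, where $U$ and $N$ are closed tubular neighbourhoods of the complementary subspaces $\RP^4$ and $\RP^1$. Their common boundary is $E=(S^4\times S^1)/{\pm1}$, and $p$ extends to the projection $p\colon U\to\RP^4$. Set $V:=p^*T\RP^4$, so that $V\oplus\R\cong5L|_U$.

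Let $s$ be a linear structure on $T\RP^4$. We will turn it into a fibrewise homeomorphism over $\RP^6$ which has rank four, or is the identity, outside a single ball. The two sides of Theorem~\ref{thm:technical} will then be two evaluations of $\mu$.

\subsection{Moving the obstruction into a ball}
Over $E$, the section $p^*s$ is homotopic to a section $s_1$ that equals $s_0$ outside a $5$-ball $D^5\subseteq E$. Trivialise $V$ over $D^5$, and let $\alpha\in\pi_5Y$ be the class of $s_1$ there. By definition of the obstruction class,
\begin{equation}\label{eq:alpha}
\langle\theta_*o(p^*s),[E]\rangle=\theta(\alpha).
\end{equation}
Choose a collar $E\times[0,3]\subseteq U$ with $\partial U=E\times\{3\}$. Put $D^6:=D^5\times[1,2]$ and $W:=U\setminus\Int D^6$. Define a section $s'$ over $W$ to be $p^*s$ outside the collar, the homotopy to $s_1$ on $E\times[0,1]$, and $s_0$ on the rest of $W$. Then $s'$ equals $s_0$ on $E$, represents $\alpha$ on $\partial D^6$, and equals $s$ on $\RP^4$.

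\subsection{Lifting to a homeomorphism}

\begin{lemma}\label{lem:H}
There is a fibrewise homeomorphism $H$ of $V|_W$ that is the identity over $E$, and whose image in $Y(V)=\Top(V)/\OO(V)$ is homotopic to $s'$ relative to $E$.
\end{lemma}

\begin{proof}
The space $\RP^6\setminus\Int D^6$ is homotopy equivalent to $\RP^5$, with $\partial D^6$ mapping to it by the universal covering. By excision, $H^*(W,E)\cong H^*(\RP^5,\RP^1)$ with any local coefficients.

As $Y$ is $2$-connected, we may assume that $s'=s_0$ on the relative $2$-skeleton, and lift it there by the identity. The obstructions to extending the lift lie in $H^{j+1}(W,E;\pi_j\SO(4))$ for $j=2,3,4$. Since $V$ is nonorientable, the generator of $\pi_1W\cong\Z/2$ acts on the coefficients through conjugation by a reflection. This exchanges the two factors of the universal cover $S^3\times S^3$ of $\SO(4)$. So the coefficient module is induced from $\pi_jS^3$, and
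\[
H^{j+1}(W,E;\pi_j\SO(4))\cong H^{j+1}(S^5,S^1;\pi_jS^3).
\]
This group is zero for $j=2,3$. For $j=4$, the isomorphism shows that restriction to $\partial D^6$ is injective. The restriction of the obstruction to $\partial D^6$ is the image of $\alpha$ under the boundary map $\pi_5Y\to\pi_4\SO(4)$, and this is zero by Lemma~\ref{lem:pi4}.
\end{proof}

\subsection{Evaluating $\mu$ in two ways}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Let $\theta$ be as in Definition~\ref{def:theta} and let $H$ be as in Lemma~\ref{lem:H}. The restriction of $H$ to $\partial D^6$ represents a lift $\widetilde\alpha\in\pi_5\Top(4)$ of $\alpha$. Since $\pi_5\Top=0$, for large $k$ the homeomorphism $H\times\Id$ of $V\oplus\R\oplus\R^k$ extends over $D^6$. Extend it further by the identity over $N$. We obtain a fibrewise homeomorphism $t$ of $5L\oplus\R^k$ over $\RP^6$, which is the identity over $\RP^1$.

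The class $c(t)$ restricts to $c(s)$ on $\RP^4$. By Proposition~\ref{prop:compute},
\[
\langle\mu(5L,z(b(t))),[\RP^6]\rangle=\langle c(t)^2,[\RP^6]\rangle=\langle c(s),[\RP^3]\rangle.
\]

On the other hand, the bundle $5L\oplus\R^k$ together with the odd map $b(t)$ is classified by a map $\RP^6\to\cG$. Over $W$ it lifts to $\cG_4$, using $V$ and $b(H)$. Over $N$ it lifts to $\BO$. Over $E=W\cap N$ both lifts come from $\BO(4)$. So we have a map of pairs
\[
(\RP^6,W\cup N)\lra(\cG,\cA).
\]
On $(D^6,\partial D^6)$ it is given by applying $b$ to a stable null-homotopy of $\widetilde\alpha$. By excision and the definition of $\widetilde\theta$,
\[
\langle\mu(5L,z(b(t))),[\RP^6]\rangle=\langle\bar\mu,[D^6,\partial D^6]\rangle=\widetilde\theta(\widetilde\alpha)=\theta(\alpha).
\]
Combining the two evaluations with~\eqref{eq:alpha} proves Theorem~\ref{thm:technical}, and with it Theorem~\ref{thm:A}, Corollary~\ref{cor:B}, and Theorem~\ref{thm:C}.
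\end{proof}

\begin{thebibliography}{GGHKP}

\bibitem[BS74]{BS} J.~C. Becker and R.~E. Schultz, \emph{Equivariant function spaces and stable homotopy theory I}, Comment. Math. Helv. \textbf{49} (1974), 1--34.

\bibitem[BMM73]{BMM} G.~Brumfiel, I.~Madsen, and R.~J. Milgram, \emph{PL characteristic classes and cobordism}, Ann. of Math. \textbf{97} (1973), 82--159.

\bibitem[CS76]{CS} S.~E. Cappell and J.~L. Shaneson, \emph{Some new four-manifolds}, Ann. of Math. \textbf{104} (1976), 61--72.

\bibitem[Cra80]{Crabb} M.~C. Crabb, \emph{$\Z/2$-homotopy theory}, London Math. Soc. Lecture Note Ser. 44, Cambridge Univ. Press, 1980.

\bibitem[CJ98]{CJ} M.~C. Crabb and I.~M. James, \emph{Fibrewise homotopy theory}, Springer, 1998.

\bibitem[FMT26]{FMT} V.~Faber, M.~Murphy, and M.~Tange, \emph{The Miyazawa homotopy four-sphere is standard}, arXiv:2612.46484.

\bibitem[FS81]{FS} R.~Fintushel and R.~J. Stern, \emph{An exotic free involution on $S^4$}, Ann. of Math. \textbf{113} (1981), 357--365.

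\bibitem[FQ90]{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Univ. Press, 1990.

\bibitem[GGH25]{GGH} D.~Gabai, D.~Gay, and D.~Hartman, \emph{Pseudo-isotopy and diffeomorphisms of the 4-sphere I: loops of spheres}, arXiv:2505.12088.

\bibitem[GGHKP]{GGHKP} D.~Gabai, D.~Gay, D.~Hartman, V.~Krushkal, and M.~Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, arXiv:2311.11196.

\bibitem[Gal24]{Galvin} D.~A.~P. Galvin, \emph{The Casson--Sullivan invariant for homeomorphisms of 4-manifolds}, arXiv:2405.07928.

\bibitem[Gif69]{Giffen} C.~H. Giffen, \emph{Smooth homotopy projective spaces}, Bull. Amer. Math. Soc. \textbf{75} (1969), 509--513.

\bibitem[Gom91]{Gompf} R.~E. Gompf, \emph{Killing the Akbulut--Kirby 4-sphere, with relevance to the Andrews--Curtis and Schoenflies problems}, Topology \textbf{30} (1991), 97--115.

\bibitem[Hae63]{Hae} A.~Haefliger, \emph{Plongements diff\'erentiables dans le domaine stable}, Comment. Math. Helv. \textbf{37} (1962/63), 155--176.

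\bibitem[HKT94]{HKT} I.~Hambleton, M.~Kreck, and P.~Teichner, \emph{Nonorientable 4-manifolds with fundamental group of order 2}, Trans. Amer. Math. Soc. \textbf{344} (1994), 649--665.

\bibitem[KPT26]{KPT} S.~Kang, J.~Park, and M.~Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the 4-sphere}, arXiv:2611.37808.

\bibitem[KS77]{KS} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Stud. 88, Princeton Univ. Press, 1977.

\bibitem[LMS86]{LMS} L.~G. Lewis, J.~P. May, and M.~Steinberger, \emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[LX23]{LX} J.~Lin and Y.~Xie, \emph{Configuration space integrals and formal smooth structures}, arXiv:2310.14156.

\bibitem[MM79]{MM} I.~Madsen and R.~J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Stud. 92, Princeton Univ. Press, 1979.

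\bibitem[MS06]{MS} J.~P. May and J.~Sigurdsson, \emph{Parametrized homotopy theory}, Math. Surveys Monogr. 132, Amer. Math. Soc., 2006.

\bibitem[OPRW25]{OPRW} P.~Orson, M.~Powell, and O.~Randal-Williams, \emph{Smoothing topological pseudo-isotopies of 4-manifolds}, arXiv:2507.16984.

\bibitem[Qui86]{Quinn} F.~Quinn, \emph{Isotopy of 4-manifolds}, J. Differential Geom. \textbf{24} (1986), 343--372.

\bibitem[Rub84]{Rub84} D.~Ruberman, \emph{Invariant knots of free involutions of $S^4$}, Topology Appl. \textbf{18} (1984), 217--224.

\bibitem[Rub98]{Rub98} D.~Ruberman, \emph{An obstruction to smooth isotopy in dimension 4}, Math. Res. Lett. \textbf{5} (1998), 743--758.

\bibitem[Seg74]{Segal} G.~Segal, \emph{Operations in stable homotopy theory}, New developments in topology, London Math. Soc. Lecture Note Ser. 11, Cambridge Univ. Press, 1974, 105--110.

\bibitem[Sto88]{Stolz} S.~Stolz, \emph{Exotic structures on 4-manifolds detected by spectral invariants}, Invent. Math. \textbf{94} (1988), 147--162.

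\bibitem[Tod62]{Toda} H.~Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Stud. 49, Princeton Univ. Press, 1962.

\bibitem[Wat18]{Wat} T.~Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\mathrm{Diff}(S^4)$}, arXiv:1812.02448.

\end{thebibliography}

\end{document}
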